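\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}

\title[Smooth subvarieties not of general type]{Smooth subvarieties not of general type in varieties with few singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth $n$-folds in $\PP^{2n}$ which are not of general type are expected to have bounded degree. Equivalently, whenever such an $n$-fold $X$ lies in a larger variety $V\subset\PP^{2n}$, some hypersurface of degree bounded in terms of $n$ and $\deg V$ should contain $X$ but not $V$. We prove this, for all $n$ and all values of $\dim V$, when $V$ has isolated singularities. In $\PP^{2n-1}$ we allow a curve of singularities. We prove analogous results for singular complete intersections and for a class of smooth ambient varieties. The case of arbitrarily singular $V$ is left open.
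\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety of dimension $n$ has embeddings of arbitrarily large degree in $\PP^{2n+1}$. Embeddings in smaller projective spaces are much rarer, and the following is expected (see \cite{Sch}, \cite{AT}).

\medskip
\noindent\textbf{Conjecture.} \emph{For $N\leq 2n$, the smooth $n$-folds in $\PP^N$ which are not of general type have bounded degree.}
\medskip

Ellingsrud and Peskine \cite{EP} proved this for surfaces in $\PP^4$, and the case of threefolds in $\PP^5$ is in \cite{BOSS}. Schneider \cite{Sch} proved it for $N\leq 2n-2$, where the Barth--Larsen theorem makes the canonical class a multiple of the hyperplane class. This leaves $N=2n-1$ and $N=2n$, where special classes of varieties are treated in \cite{IT}, \cite{Sab}, \cite{AT}. There are also results for other ambient varieties. Surfaces in the quadric fourfold are treated in \cite{AS}. Ciliberto and Di Gennaro \cite{CD1}, \cite{CD2} treat subvarieties of codimension two, and more generally of low codimension, under hypotheses on the cohomology of the ambient variety.

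For irreducible varieties $X\subsetneq V\subset\PP^N$, let $a(X,V)$ be the least degree of a hypersurface containing $X$ but not $V$. Since $X$ is an intersection of cones, $a(X,V)\leq\deg X$. By B\'ezout's theorem and induction on $\dim V$, the conjecture is equivalent to the following statement: if $X$ is a smooth $n$-fold not of general type and $N\leq 2n$, then $a(X,V)$ is bounded in terms of $N$ and $\deg V$. We prove this statement when $V$ is not too singular. Below $H$ is the hyperplane class, and $\dim\varnothing=-1$.

\begin{maintheorem}\label{thmA}
Let $N=2n$ or $2n-1$, and put $\sigma=2n-N$. Let $X\subsetneq V\subset\PP^N$ be varieties with $X$ smooth of dimension $n$. Suppose that
\begin{equation}\label{eq:sing}
\dim\Sing V\leq\sigma\qquad\text{or}\qquad\dim(X\cap\Sing V)<\sigma .
\end{equation}
There is a constant $C$, depending only on $N$ and $\deg V$, such that $K_X-kH$ is big for every integer $k\geq0$ with $a(X,V)\geq C(k+1)$. In particular, if $X$ is not of general type then $a(X,V)<C$.
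\end{maintheorem}

To see what this says about the conjecture, suppose $X_i\subset\PP^N$ are smooth $n$-folds not of general type with $\deg X_i\to\infty$. Pass to a subsequence lying on varieties $V_i$ of bounded degree and of the least possible dimension. Then $a(X_i,V_i)\to\infty$. So for large $i$ the singular locus of $V_i$ has dimension at least $\sigma+1$, and meets $X_i$ in dimension at least $\sigma$. We do not exclude such sequences, and so we do not prove the conjecture itself.

When $V$ is a complete intersection, it may be more singular and $N$ may be arbitrary.

\begin{maintheorem}\label{thmB}
Let $V\subset\PP^N$ be an irreducible and reduced complete intersection of dimension $n+e$, where $1\leq e\leq n-1$. Let $X\subset V$ be a smooth $n$-fold. If \eqref{eq:sing} holds with $\sigma=n-e-1$, then the conclusion of Theorem \ref{thmA} holds.
\end{maintheorem}

Finally, we consider smooth ambient varieties. Let $N^e(V)$ be the $\QQ$-vector space of cycles of codimension $e$ modulo numerical equivalence.

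\begin{maintheorem}\label{thmC}
Let $V\subset\PP^N$ be a smooth variety of dimension $n+e$, where $1\leq e\leq n$. Suppose one of the following holds:
\begin{enumerate}
\item $\dim N^e(V)=1$;
\item $e=n$ and the intersection form on $N^n(V)$ is positive definite.
\end{enumerate}
Then the conclusion of Theorem \ref{thmA} holds for every smooth $n$-fold $X\subset V$. In particular, the smooth $n$-folds in $V$ which are not of general type lie on divisors of bounded degree.
\end{maintheorem}

No assumption is made on the Picard group of $X$. The examples in \S3 show that Theorem \ref{thmA} fails for $N=2n+1$, and that Theorem \ref{thmC}(1) fails for $e=n+1$.

All three theorems come from a comparison of Chern classes of $E=N_{X/\PP^N}(-1)$. Let $e$ be the codimension of $X$ in $V$. The self-intersection formula in $V$ forces $c_e(E)$ to have size about $\deg X$. The equations of $X$ force the lower Chern classes to have size at most about $\deg X/a(X,V)$. The Hodge index theorem turns this gap into bigness of $K_X$.

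\section{Notations, conventions and lemmas}

We work over $\mathbb{C}$. Varieties are irreducible and reduced, subvarieties are closed in the ambient projective space, and cohomology has rational coefficients. We write $V_{\reg}$ for the smooth locus of $V$. We use freely that a Schur polynomial in the Chern classes of a globally generated bundle takes effective cycles to effective cycle classes \cite[Example 12.1.7]{Ful}.

We need the following converse to B\'ezout's theorem, due to Chardin and Philippon \cite{CP}; see also Walsh \cite{Wal}. There is a constant $C_0=C_0(N)$ such that every subvariety $X\subset\PP^N$ of codimension $c$ is an irreducible component of an intersection of $c$ hypersurfaces whose degrees have product at most $C_0\deg X$. We first make this intersection transversal along $X$, by the familiar device of deflation with Jacobian determinants.

\begin{lemma}\label{lem:equations}
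There is a constant $C_1=C_1(N)$ with the following property. For every subvariety $X\subset\PP^N$ of codimension $c$, there are forms $g_1,\dots,g_c$ vanishing on $X$, with independent differentials at a general point of $X$, such that $\prod_j\deg g_j\leq C_1\deg X$.
\end{lemma}

\begin{proof}
We work in an affine chart meeting $X$, and homogenize at the end. Let $(R,\mathfrak m)$ be the local ring of $\PP^N$ at the generic point of $X$. By the result just quoted, $R$ has a system of parameters consisting of polynomials $f_1,\dots,f_c$ of degrees $a_1\leq\dots\leq a_c$, with $\prod_ja_j\leq C_0\deg X$.

We construct by induction polynomials $g_1,\dots,g_j\in\mathfrak m$, independent modulo $\mathfrak m^2$, such that each $\deg g_i/a_i$ is bounded in terms of $N$. Suppose $g_1,\dots,g_{j-1}$ are given, with $\deg g_i\leq\kappa a_i$. The ring $R'=R/(g_1,\dots,g_{j-1})$ is regular. The ideal $(f_1,\dots,f_l)$ has height $l$, so it lies in no prime of height $l-1$. Hence, if $h_l$ is a general linear combination of $f_1,\dots,f_l$ for $j\leq l\leq c$, then $g_1,\dots,g_{j-1},h_j,\dots,h_c$ is a system of parameters of $R$. Let $\nu\geq1$ be the order of $h_j$ in $R'$. By the refined B\'ezout theorem \cite[\S12.3]{Ful},
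\[
\nu\leq\operatorname{length}R'/(h_j,\dots,h_c)\leq\frac{\kappa^{j-1}\prod_ia_i}{\deg X}\leq\kappa^{j-1}C_0 .
\]

For a set $I$ of $j$ coordinates, let $\partial_Ih$ be the Jacobian determinant of $(g_1,\dots,g_{j-1},h)$ with respect to $I$. The derivations $\partial_I$ kill $g_1,\dots,g_{j-1}$, and they span the tangent space of $\{g_1=\dots=g_{j-1}=0\}$ at a general point of $X$. So if $h$ has order $r\geq2$ in $R'$, some $\partial_Ih$ has order $r-1$. Also $\deg\partial_Ih\leq\deg h+N\kappa a_j$. Applying $\nu-1$ suitable derivations to $h_j$, we get a polynomial $g_j$ of order $1$ in $R'$ and of degree at most $(1+\nu N\kappa)a_j$. This completes the induction.
\end{proof}

The next three lemmas concern the following setup.

\medskip
\noindent\textbf{Setup:} Let $V\subset\PP^N$ be a variety of dimension $n+e$ and degree $s$, where $1\leq e\leq n$. Let $X\subset V$ be a smooth subvariety of dimension $n$ and degree $d$, with
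\[
\dim(X\cap\Sing V)<n-e .
\]
Put $c=N-n$ and $a=a(X,V)$. The bundle $E=N_{X/\PP^N}(-1)$ is a quotient of $\OO_X^{N+1}$ of rank $c$. So
\[
L=c_1(E)+H=K_X+(n+2)H
\]
is very ample. Put
\[
\mu=\frac{L^n}{L^{n-1}H}\geq1 .
\]
Let $Z\subset X$ be the intersection of $n-e$ general members of $|L|$. It is a projective variety of dimension $e$ contained in $V_{\reg}$, and $\deg Z=H^eL^{n-e}$. We write $X\cdot Z$ for the intersection number in $V_{\reg}$.

\begin{lemma}\label{lem:lower}
In the setup, for $0\leq i<e$ we have
\[
c_i(E)H^{e-i}L^{n-e}\leq2^NC_1\,\frac da\,\deg Z .
\]
\end{lemma}

\begin{proof}
Take $g_1,\dots,g_c$ as in Lemma \ref{lem:equations}, of degrees $b_1,\dots,b_c$. At a general point of $X$, the variety $V$ is smooth of codimension $c-e$. So at most $c-e$ of the $g_j$ vanish on $V$, and at least $e$ of the $b_j$ are $\geq a$. A product of $i<e$ of the $b_j$ omits one of these, so it is at most $C_1d/a$. Hence the $i$-th elementary symmetric function $\varepsilon_i$ of the $b_j$ satisfies $\varepsilon_i\leq2^NC_1d/a$.

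It remains to show $c_i(E)H^{e-i}L^{n-e}\leq\varepsilon_i\deg Z$. This is clear for $i=0$. For $i\geq1$, let $W\subset Z$ be a general linear section of dimension $i$. The differentials of the $g_j$ give a map
\[
E\longrightarrow F=\bigoplus_j\OO_X(b_j-1),
\]
which is an isomorphism over a dense open subset $U$ of $W$. Take $c-i+1$ general sections of $E|_W$. They are dependent at exactly $c_i(E)\cdot W$ points, all in $U$. These are isolated points of the dependency locus of the image sections in $F|_W$. An isolated point has positive local intersection multiplicity, so it persists under a small perturbation of the sections. As $F$ is globally generated, a general perturbation is dependent at exactly $c_i(F)\cdot W$ points. So $c_i(E)\cdot W\leq c_i(F)\cdot W\leq\varepsilon_i\deg Z$.
\end{proof}

The proof of the next lemma uses the simplest case of the reverse Khovanskii--Teissier inequality (see \cite{LX}). Inequalities of this kind for Chern classes also appear in \cite{RT}.

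\begin{lemma}\label{lem:hodge}
In the setup, $c_e(E)L^{n-e}\leq2^{e-1}\mu\,c_{e-1}(E)HL^{n-e}$.
\end{lemma}

\begin{proof}
For $1\leq i\leq e$ put
\[
u_i=c_i(E)L^{n-i},\qquad w_i=c_{i-1}(E)HL^{n-i}.
\]
These are nonnegative. We show $u_i\leq2^{i-1}\mu w_i$ by induction. For $i=1$, we have $u_1\leq L^n=\mu w_1$.

Let $p:P\to X$ be the bundle of lines in the kernel of $\OO_X^{N+1}\to E$, and let $\tau$ be the pullback of the hyperplane class under the tautological map $P\to\PP^N$. Then $\dim P=2n$, the class $\tau$ is nef, and $p_*\tau^{n+j}=c_j(E)$. For $i\geq2$, define a bilinear form on divisor classes of $P$ by
\[
q(A,B)=A\cdot B\cdot\tau^{n+i-2}L^{n-i}.
\]
By the Hodge index theorem, $q$ has at most one positive eigenvalue. We claim that for nef $A$ and $B$,
\begin{equation}\label{eq:reverse}
q(\tau,\tau)\,q(A,B)\leq2\,q(\tau,A)\,q(\tau,B).
\end{equation}
This is clear if $q(\tau,\tau)=0$. Otherwise write $A=x\tau+A'$ and $B=y\tau+B'$, with $A',B'$ in $\tau^\perp$, where $q$ is negative semidefinite. From $q(A,A)\geq0$ we get $-q(A',A')\leq x^2q(\tau,\tau)$, and similarly for $B'$. By Cauchy--Schwarz, $q(A',B')\leq xy\,q(\tau,\tau)$, which gives \eqref{eq:reverse}.

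With $A=H$ and $B=L$, inequality \eqref{eq:reverse} reads $u_iw_{i-1}\leq2w_iu_{i-1}$. This gives the induction step if $w_{i-1}>0$. If $w_{i-1}=0$, then $u_{i-1}=0$ by induction. Since $c_1c_{i-1}-c_i$ is a Schur polynomial, $u_i\leq c_1(E)c_{i-1}(E)L^{n-i}\leq u_{i-1}=0$, and we are again done.
\end{proof}

\begin{lemma}\label{lem:compare}
In the setup, with $C_2=(N+1)(Ns)^N$, we have
\[
X\cdot Z\leq c_e(E)L^{n-e}+C_2\sum_{i=0}^{e-1}c_i(E)H^{e-i}L^{n-e}.
\]
\end{lemma}

\begin{proof}
The bundle $Q=N_{V_{\reg}/\PP^N}(-1)$ is globally generated. So is $Q^*(s-1)$, because the hypersurface cones of degree $s$ over $V$ cut out $V$ scheme-theoretically at its smooth points \cite{Mum}. Hence $c_1(Q)$ and $NsH-c_1(Q)$ are nef on $Z$.

Write $c(Q)^{-1}=\sum_j(-1)^jS_j$. Both $S_j$ and $c_1(Q)^j-S_j$ are nonnegative combinations of Schur polynomials. So for every effective $j$-cycle $\gamma$ on $Z$,
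\begin{equation}\label{eq:segre}
0\leq S_j\cdot\gamma\leq(Ns)^jH^j\cdot\gamma .
\end{equation}
On $X\cap V_{\reg}$ we have an exact sequence $0\to N_{X/V}(-1)\to E\to Q\to0$. By the self-intersection formula,
\[
X\cdot Z=c_e(N_{X/V})\cdot Z=\sum_{i+j\leq e}(-1)^j\,S_j\,c_i(E)\,H^{e-i-j}\cdot Z .
\]
The term with $i=e$ is $c_e(E)L^{n-e}$. To the other terms apply \eqref{eq:segre} with $\gamma=c_i(E)H^{e-i-j}\cap[Z]$.
\end{proof}

The last two lemmas will determine the class of $X$ in $V$. The first adapts Hartshorne's proof of Barth's theorem \cite{Har} to singular varieties.

\begin{lemma}\label{lem:barth}
Let $V\subset\PP^N$ be a variety of dimension $n+e$, with $e\geq1$, and let $\sigma\geq0$. Suppose one of the following holds:
\begin{enumerate}
\item[(i)] $\sigma=2n-N$ and $V\neq\PP^N$;
\item[(ii)] $\sigma=n-e-1$ and $V$ is a complete intersection.
\end{enumerate}
Put $m=n-\sigma$, so that $m>e$. Let $V'$ be the section of $V$ by a general linear subspace of codimension $\sigma$. Let $\alpha\in H^{2e}(V_{\reg})$ and $\alpha'\in H^{2e}(V')$ have the same restriction to $V'\cap V_{\reg}$. If $\alpha'H^m\cdot[V']=0$, then $\alpha=0$.
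\end{lemma}

\begin{proof}
We have $2e<m+e=\dim V'$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, the map $H^{2e}(V_{\reg})\to H^{2e}(V'\cap V_{\reg})$ is injective. So it suffices to show that $\alpha'$ vanishes on the smooth locus of $V'$.

In case (ii), $V'$ is a complete intersection of dimension $2e+1$. By the Lefschetz theorem, which holds for singular complete intersections, $H^{2e}(V')=\QQ H^e$. So $\alpha'=0$.

In case (i), $V'$ has codimension $m-e$ in $\PP=\PP^{2m}$. Let $U\subset\PP$ be an open neighbourhood which deformation retracts onto $V'$, and regard $\alpha'$ as a class on $U$. The fundamental class of $V'$ lies in $H^{2m-2e}(U,U\setminus V')$. Its product with $\alpha'$ lies in
\[
H^{2m}(U,U\setminus V')=H^{2m}(\PP,\PP\setminus V'),
\]
and so maps to a multiple $\lambda H^m$ in $H^{2m}(\PP)$. Restricting to $V'$, we get $(\deg V)\,\alpha'H^{m-e}=\lambda H^m$. Multiplying by $H^e$ and evaluating on $[V']$ gives $\lambda=0$. So $\alpha'H^{m-e}=0$.

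By the hard Lefschetz theorem for intersection cohomology \cite{BBD}, multiplication by $H^{m-e}$ is injective on $IH^{2e}(V')$. So $\alpha'$ maps to zero in $IH^{2e}(V')$. Restriction to the smooth locus factors through this group.
\end{proof}

Let $V,\sigma,m$ be as in Lemma \ref{lem:barth}, and suppose $\dim\Sing V\leq\sigma$. By Hironaka's theorem there are a resolution $\pi:\widetilde V\to V$, which is an isomorphism over $V_{\reg}$, a divisor $A=\sum_jr_jF_j$ with all $r_j\geq1$, and an integer $t$, such that:
\begin{itemize}
\item the $F_j$ are smooth, and $\sum_jF_j$ is a simple normal crossing divisor with support $\pi^{-1}(\Sing V)$;
\item the divisor $M=tH-A$ is ample.
\end{itemize}
Let $X\subset V$ be a smooth $n$-fold with strict transform $\widetilde X$. Choose the section $V'$ general with respect to all these data, and put $Y=\pi^{-1}(V')$ and $G_j=F_j\cap Y$. Then $Y$ and the $G_j$ are smooth. The union of the $G_j$ is the preimage of the finite set $S=V'\cap\Sing V$.

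\begin{lemma}\label{lem:local}
In this situation, the effective $(m-1)$-cycle $\widetilde X\cdot G_j$ on $G_j$ has $M$-degree at most $|S|\,r^m$, where $r=\max_jr_j$.
\end{lemma}

\begin{proof}
The variety $X'=X\cap V'$ is smooth of dimension $m$, and $\widetilde X'=\widetilde X\cap Y$ is its strict transform. A function on projective space vanishing to order $lr$ at a point of $S$ pulls back to a local section of $\OO_Y(-lA)$. So a section of $\OO_{X'}(lt)$ vanishing to order $lr$ at each point of $X'\cap S$ gives a section of $\OO_{\widetilde X'}(lM)$. Since $X'$ is smooth, each point imposes at most $\binom{lr+m-1}{m}$ conditions. Letting $l\to\infty$, we get
\[
M^m\cdot\widetilde X'\geq t^m\deg X-|S|\,r^m .
\]
On the other hand $H$ is trivial on each $G_j$, so
\[
M^m\cdot\widetilde X'=t^m\deg X-\sum_jr_j\,M^{m-1}\cdot G_j\cdot\widetilde X' .
\]
Every term of the sum is nonnegative and $r_j\geq1$. The lemma follows.
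\end{proof}

\section{Examples}

The following examples show the role of the hypotheses. The constructions are standard.

\begin{example}
Let $V=\PP^{2n+1}$. There are smooth rational $n$-folds $X\subset V$ with $a(X,V)$ arbitrarily large. So Theorem \ref{thmA} fails for $N=2n+1$, and Theorem \ref{thmC}(1) fails for $e=n+1$.
\end{example}

\begin{proof}
Fix $t\geq1$ and $k\geq(t+1)^{2n+1}$. For $0\leq i\leq2n+1$, consider the forms $x_0^{k-m_i}x_1^{m_i}$ on $\PP^n$, where $m_i=(t+1)^i$. The monomials of degree $t$ in these forms are distinct, hence linearly independent. The same therefore holds for $2n+2$ general forms of degree $k$. These embed $\PP^n$ in $\PP^{2n+1}$, and the image lies on no hypersurface of degree $t$.
\end{proof}

\begin{example}
Let $n\geq2$ and $V=\PP^1\times\PP^{n+e-1}$ in its Segre embedding. Let $X=\PP^1\times B$, where $B$ is a smooth complete intersection of $e$ hypersurfaces of degree $k$. Then $X$ is ruled and $a(X,V)=k$. So Theorem \ref{thmC} needs some hypothesis on $N^e(V)$.
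\end{example}

\begin{proof}
A nonzero form of bidegree $(t,t)$ vanishing on $X$ exists exactly when $t\geq k$.
\end{proof}

\begin{example}\label{ex:cone}
Let $n\geq2$, let $x_1,\dots,x_n,y_1,\dots,y_n,z$ be coordinates on $\PP^{2n}$, and let $f,g$ be general forms of degree $k$. Let $X$ be the locus where
\[
\begin{pmatrix}x_1&\cdots&x_n&f\\ y_1&\cdots&y_n&g\end{pmatrix}
\]
has rank at most $1$, and let $V$ be the corresponding locus for the first $n$ columns. Then $V$ has one singular point, and $X$ is a smooth $n$-fold through it. The class of $X$ in $V_{\reg}$ is not a multiple of $H$.
\end{example}

\begin{proof}
The variety $V$ is the cone over $\PP^1\times\PP^{n-1}$. It has a small resolution $\{ux_i+vy_i=0\text{ for all }i\}\subset\PP^1\times\PP^{2n}$. The entries of the matrix have no common zero, so $X$ is isomorphic to the divisor $uf+vg=0$ on this resolution. This divisor is smooth by Bertini's theorem. Its class is $kH+F$, where $F$ is a fibre over $\PP^1$. It has degrees $k+1$ and $k$ on the two kinds of lines in $\PP^1\times\PP^{n-1}\subset V_{\reg}$.
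\end{proof}

\begin{example}
Quadrics of dimension divisible by $4$, and all Grassmannians of lines, satisfy hypothesis (2) of Theorem \ref{thmC}.
\end{example}

\begin{proof}
In both cases the Schubert classes of middle dimension form an orthonormal basis.
\end{proof}

\section{Proofs}

We begin with a numerical criterion.

\begin{theorem}\label{thm:criterion}
In the setup, suppose that
\begin{equation}\label{eq:positive}
X\cdot Z\geq\frac d{2s}\deg Z .
\end{equation}
There is a constant $C_3=C_3(N,s)$ such that $K_X-kH$ is big for every integer $k\geq0$ with $a\geq C_3(k+1)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:compare}, \ref{lem:hodge} and \ref{lem:lower},
\[
\frac d{2s}\deg Z\leq X\cdot Z\leq\bigl(2^{e-1}\mu+eC_2\bigr)\,2^NC_1\,\frac da\,\deg Z .
\]
Since $\mu\geq1$ and $e\leq N$, this gives $a\leq C'\mu$, where $C'=2^{N+1}sC_1(2^N+NC_2)$.

By Siu's criterion \cite[Theorem 2.2.15]{Laz}, a difference $D_1-D_2$ of nef divisors on an $n$-fold is big if $D_1^n>nD_1^{n-1}D_2$. So $K_X-kH=L-(n+2+k)H$ is big if $\mu>n(n+2+k)$. We may therefore take $C_3=(N+2)^2C'$.
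\end{proof}

Next we show that the class of $X$ in $V$ is a multiple of $H^e$, up to an error which does not grow with $d$. By Example \ref{ex:cone}, the error can be nonzero.

\begin{proposition}\label{prop:class}
Let $V$ and $\sigma$ be as in Lemma \ref{lem:barth}, with $\deg V=s$. Let $X\subset V$ be a smooth $n$-fold of degree $d$ satisfying \eqref{eq:sing}. There is a constant $C_4=C_4(N,s)$ such that for every projective variety $W\subset V_{\reg}$ of dimension $e$,
\[
\Bigl|\,X\cdot W-\frac ds\deg W\Bigr|\leq C_4\deg W .
\]
\end{proposition}

\begin{proof}
\textbf{Case 1:} $\dim(X\cap\Sing V)<\sigma$.

The variety $X'=X\cap V'$ is closed in $V'$ and lies in its smooth locus. By excision it has a class in $H^{2e}(V',V'\setminus X')$, hence in $H^{2e}(V')$. Apply Lemma \ref{lem:barth} to $\alpha=[X]-\frac dsH^e$ and $\alpha'=[X']-\frac dsH^e$. We get $\alpha=0$, so $X\cdot W=\frac ds\deg W$.

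\medskip
\textbf{Case 2:} $\dim\Sing V\leq\sigma$.

We use the notation introduced before Lemma \ref{lem:local}. Define
\[
\rho:H^{2e}(\widetilde V)\longrightarrow\Bigl(\bigoplus_jH^{2e}(G_j)\Bigr)\oplus\QQ,\qquad\rho(\alpha)=\bigl((\alpha|_{G_j})_j,\ \alpha\cdot H^n\bigr).
\]

\textbf{Claim:} If $\rho(\alpha)=0$, then $\alpha$ vanishes on $V_{\reg}$.

Let $G=\bigcup_jG_j$. A class on the smooth projective variety $Y$ which vanishes on every $G_j$ vanishes on $G$, by \cite[Proposition 8.2.7]{De3}. So $\alpha|_Y$ comes from $H^{2e}(Y,G)=H^{2e}(V',S)$, and hence from a class $\alpha'\in H^{2e}(V')$. We have $\alpha'H^m\cdot[V']=\alpha\cdot H^n=0$. The claim now follows from Lemma \ref{lem:barth}.

\medskip
Suppose no constant $C_4$ exists. Then there is a sequence $(X_i,V_i,W_i)$, with $N,n,e,\sigma,s$ fixed, such that
\begin{equation}\label{eq:unbounded}
\frac{|\alpha_i\cdot W_i|}{\deg W_i}\longrightarrow\infty,\qquad\text{where }\alpha_i=[\widetilde X_i]-\frac{\deg X_i}{s}H^e .
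\end{equation}
The number $\alpha_i\cdot W_i$ does not depend on the choice of resolution.

The $V_i$ form a bounded family. A resolution of the generic member of a family, with the data $F_j,r_j,t$, spreads out over a dense open subset of the base. So by noetherian induction, after passing to a subsequence, we may take the resolutions $\widetilde V_i$ and their divisors $F_j$ to be fibres of one smooth family, with $r_j$ and $t$ independent of $i$. For each $i$ choose a general linear section $V_i'$, giving divisors $G_{i,j}$ and a finite set $S_i$. The numbers $|S_i|$ are bounded. By Lemma \ref{lem:local}, the cycles $\widetilde X_i\cdot G_{i,j}$ have bounded degree.

Linear subspaces, and effective cycles of bounded degree in the fibres of a projective family, are parametrized by schemes of finite type. Stratifying these schemes and passing to a subsequence again, we obtain:
\begin{itemize}
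\item a smooth connected quasi-projective variety $T$, with points $t_i$;
\item smooth projective families $\mathcal G_j\subset\mathcal V$ over $T$, with fibres $G_{i,j}\subset\widetilde V_i$ at $t_i$;
\item line bundles $H$ and $M$ on $\mathcal V$ inducing the given ones on $\widetilde V_i$, with $M$ relatively ample;
\item global sections $\gamma_j$ of the local systems of degree $2e$ cohomology of the fibres of $\mathcal G_j$, with $\gamma_j(t_i)=[\widetilde X_i]|_{G_{i,j}}$.
\end{itemize}

The maps $\rho$ form a morphism of local systems on $T$. Let $\gamma=((\gamma_j)_j,0)$, a global section of its target. Since $H$ is trivial on $G_{i,j}$, we have $\rho(\alpha_i)=\gamma(t_i)$. So $\gamma$ is a section of the image of $\rho$. The source of $\rho$ is semisimple \cite[Th\'eor\`eme 4.2.6]{De2}, so $\gamma=\rho(\beta)$ for a global section $\beta$. By the theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{De2}, $\beta$ is induced by a class $\overline\beta$ on a smooth projective compactification $\overline{\mathcal V}$ of $\mathcal V$. Applying the claim to $\alpha_i-\beta(t_i)$, we get
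\[
\alpha_i\cdot W_i=\overline\beta\cdot W_i .
\]

Let $\omega$ be an ample class on $\overline{\mathcal V}$. Represent $\omega$ by a K\"ahler form and $\overline\beta$ by a smooth form. By compactness, there is a constant $b$ with $|\overline\beta\cdot W|\leq b\,\omega^e\cdot W$ for all $e$-dimensional subvarieties $W\subset\overline{\mathcal V}$. Choose $l$ such that $lM-\omega$ is relatively ample over $T$. As $W_i$ is disjoint from the divisors $F_j$, we have $M=tH$ on $W_i$. Hence
\[
|\alpha_i\cdot W_i|\leq b\,l^eM^e\cdot W_i=b\,(lt)^e\deg W_i ,
\]
contradicting \eqref{eq:unbounded}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thmC}:} We are in the setup. In case (1), $X$ is numerically equivalent to $\frac dsH^e$, so $X\cdot Z=\frac ds\deg Z$. In case (2) we have $Z=X$, and the Cauchy--Schwarz inequality gives $d^2=(X\cdot H^n)^2\leq s\,(X\cdot X)$. So \eqref{eq:positive} holds in both cases, and Theorem \ref{thm:criterion} applies. \qed

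\medskip
\noindent\textit{Proof of Theorems \ref{thmA} and \ref{thmB}:} Let $e=\dim V-n$. If $V=\PP^N$, then $e\leq n$ and Theorem \ref{thmC}(1) applies. Otherwise $V$ and $\sigma$ are as in Lemma \ref{lem:barth}, and in particular $\sigma<n-e$. By \eqref{eq:sing}, $\dim(X\cap\Sing V)\leq\sigma<n-e$, so we are in the setup.

Put $C=\max\{C_3,\,2sC_4\}$, and suppose $a\geq C(k+1)$. Then $d\geq a\geq2sC_4$. By Proposition \ref{prop:class},
\[
X\cdot Z\geq\Bigl(\frac ds-C_4\Bigr)\deg Z\geq\frac d{2s}\deg Z .
\]
By Theorem \ref{thm:criterion}, $K_X-kH$ is big. \qed

\begin{remark}
The argument stops at Lemma \ref{lem:local} when $\dim\Sing V>\sigma$. The singular locus of $V'$ then has positive dimension, and $X'$ may meet it in a number of points which grows with $d$. We do not know how to prove \eqref{eq:positive} in that case.
\end{remark}

\end{document}
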